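# A Griesmer bound for the Wiener norm, and Littlewood's conjecture modulo a prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, the least Wiener norm of a subset of $\mathbb F_p^d$ of given size, for all primes $p$ and all $d$. The answer is a Griesmer-type sum, with one term for each step of a chain of residual codes. The case $d=1$ is Littlewood's conjecture modulo a prime, also called the Littlewood–Gowers problem. The case $p=2$ proves a conjecture of Sanders on sets of density close to $1/3$.

## 1. Introduction

For a function $F$ on a finite or compact abelian group $G$, put
$$\widehat F(\gamma)=\mathbb E_{x\in G}F(x)\overline{\gamma(x)},\qquad \|\widehat F\|_1=\sum_{\gamma\in\widehat G}|\widehat F(\gamma)|.$$
The latter is the *Wiener norm* of $F$. We write $\|\alpha\|$ for the distance from $\alpha\in\mathbb R$ to the nearest integer. Logarithms are natural.

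### Previous results

Littlewood conjectured that $\int_0^1|\sum_{a\in A}e^{2\pi ia\theta}|\,d\theta\gg\log|A|$ for finite $A\subset\mathbb Z$. This was proved by Konyagin [2] and by McGehee, Pigno and Smith [3]. The recent preprint [4] announces the sharp constant and an inverse theorem over $\mathbb Z$.

The conjectured analogue modulo a prime is
$$\|\widehat{1_A}\|_1\gg\log|A|\qquad(A\subset\mathbb Z/p\mathbb Z,\ \ 2\le|A|\le p/2).\tag{1}$$
For dense sets this is the Green–Konyagin–Littlewood conjecture [5, 6]. To my knowledge the best previous results are the following.

* For density bounded away from $0$ and $1$, Green and Konyagin [5] proved the lower bound $\gg(\log p/\log\log p)^{1/3}$. Sanders [6] improved it to $\gg(\log p)^{1/2}(\log\log p)^{-3/2}$.
* Konyagin and Shkredov [7] proved (1) when $|A|\le\exp((\log p/\log\log p)^{1/3})$.
* For arbitrary sizes, after work in [8, 9], Sanders's quantitative idempotent theorem [10] gives $(\log|A|)^{1/4-o(1)}$. Gabdullin [11] obtained bounds in $\mathbb F_p^d$.

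For a set of density within $\eta$ of $1/3$ in a compact vector space over $\mathbb F_2$, Sanders [12] proved $\|\widehat{1_A}\|_1\gg\log\log(1/\eta)$. He conjectured $\|\widehat{1_A}\|_1\gg\log(1/\eta)$.

### New results

Define
$$\mathcal G_p(\alpha)=\sum_{s\ge0}\log\bigl(1+p\,\|p^s\alpha\|\bigr).$$
If $\alpha\in p^{-d}\mathbb Z$, the terms with $s\ge d$ vanish. Throughout, $c=10^{-9}$. No attempt is made to optimise constants.

**Theorem 1.** Let $p$ be prime and $d\ge1$.

(a) Every $F:\mathbb F_p^d\to\mathbb Z$ with mean $\alpha$ satisfies $\sum_{\gamma\ne1}|\widehat F(\gamma)|\ge c\,\mathcal G_p(\alpha)$.

(b) For every $\alpha\in p^{-d}\mathbb Z\cap(0,1)$, some $A\subset\mathbb F_p^d$ of density $\alpha$ satisfies $\|\widehat{1_A}\|_1\le C\,\mathcal G_p(\alpha)$, where $C$ is an absolute constant.

Taking $d=1$ proves (1) in its whole range.

**Corollary 2.** For every prime $p$ and every $A\subset\mathbb Z/p\mathbb Z$,
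$$\|\widehat{1_A}\|_1\ge c\log\bigl(1+\min(|A|,\,p-|A|)\bigr).$$

**Theorem 3.** Let $G$ be a compact abelian group and let $A\subset G$ have measure $\alpha$.

(a) If $\widehat G$ has no nontrivial subgroup of order at most $M$, then $\|\widehat{1_A}\|_1\ge c\log(1+M\|\alpha\|)$.

(b) If $G$ is a vector space over $\mathbb F_p$, then $\|\widehat{1_A}\|_1\ge c\,\mathcal G_p(\alpha)$. In particular, if $p=2$ and $|\alpha-1/3|\le\eta\le1/6$, then $\|\widehat{1_A}\|_1\gg\log(1/\eta)$.

Part (b) proves Sanders's conjecture. He also proposed a common generalisation of the two problems to all compact abelian groups. A short example in Section 7 shows that this generalisation is false.

### The method

The starting point is the work of Grezet, Freij-Hollanti, Westerbäck and Hollanti [1] on locally repairable codes. They measure local pieces by rank instead of size. They then descend a chain of consecutive residual codes, collecting one term of the Griesmer sum at each step.

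Here is the connection. The weight function of a linear code is an integer-valued function on the message space $\mathbb F_p^d$. Its nontrivial Fourier coefficients are $-1/p$ times the projective multiplicities of the columns. Their absolute sum is therefore $1-1/p$ times the number of nonzero columns. Passing to a residual code restricts these coefficients to a hyperplane.

We regard an arbitrary integer-valued function as a code with complex multiplicities, and take residuals of it in Section 5. Positivity is lost, so each step needs a new estimate. Sections 2–4 obtain it by comparing two bounds for the rank of random local pieces.

Some ingredients are classical. Using integer Hankel determinants to find recurrences goes back to Kronecker and Pisot (see [13]). Initial segments of the support are central in [3]. Restricting a spectrum to a random subspace is used in [14].

Apart from standard algebra and Fourier analysis, we need only the maximal ergodic inequality [15, Chapter 2]. For finite $G$, $x\in G$, $\varphi:G\to[0,\infty)$ and $\lambda>0$, it states that
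$$\mathbb P_{y\in G}\Bigl(\sup_{L\ge1}\frac1L\sum_{j=0}^{L-1}\varphi(y+jx)>\lambda\Bigr)\le\frac{\mathbb E\varphi}{\lambda}.\tag{2}$$

## 2. Two estimates for rank

The first estimate uses integrality. Here $|v|$ denotes the Euclidean norm.

**Lemma 4.** Let $T$ be an $m\times m$ integer matrix. Suppose that $T=R+\sum_\lambda v_\lambda w_\lambda^{\mathsf T}$, where the sum is finite, $R$ is a complex matrix and $v_\lambda,w_\lambda\in\mathbb C^m$. Then
$$(\log2)\operatorname{rank}T\le\sum_{i,j}|R_{ij}|^2+2\sum_\lambda\log(1+|v_\lambda||w_\lambda|).$$

*Proof.* Put $D(B)=\det(I+BB^*)^{1/2}$. This is the volume spanned by the rows of $(I\mid B)$, that is, the square root of their Gram determinant. We claim that
$$D(B+vw^{\mathsf T})\le(1+|v||w|)\,D(B).\tag{3}$$

Since $D(UB)=D(B)$ for unitary $U$, we may assume that $v$ is a multiple of the first basis vector. Then only the first row of $(I\mid B)$ changes, by a vector of length $|v||w|$. The volume is the volume of the other rows times the distance of the first row from their span. That distance is at least $1$, because the first row has first coordinate $1$ and the others have first coordinate $0$. It increases by at most $|v||w|$. This proves (3).

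Next, $D(R)^2\le\exp(\operatorname{tr}RR^*)=\exp\sum_{i,j}|R_{ij}|^2$.

Finally, $D(T)^2$ is the sum of all principal minors of $TT^{\mathsf T}$, including the empty minor $1$. These minors are nonnegative integers, and those indexed by independent sets of rows are positive. Hence $D(T)^2\ge2^{\operatorname{rank}T}$. Apply (3) once for each $\lambda$ and take logarithms. ∎

The second estimate uses the ordering of $\mathbb N_0=\{0,1,2,\dots\}$.

**Lemma 5.** Let $n\ge2$ be an integer, and let $e:\mathbb N_0\to\mathbb Q$ vanish on $\{0,\dots,n-1\}$. Put
$$\nu(L)=\#\{0\le j<L:e(j)\ne0\}.$$
Suppose that $\nu(L)\ge L/n$ for some integer $L\ge1$, and take the least such $L$. Let $m=\lceil n/8\rceil$, and let $x_1,\dots,x_m,y_1,\dots,y_m$ be independent and uniform in $\{0,\dots,L-1\}$. Then
$$\mathbb E\operatorname{rank}\bigl(e(x_i+y_j)\bigr)_{i,j}\ge n/512.$$

*Proof.* Let $S=\{0\le j<L:e(j)\neq0\}$. Clearly $L>n$. By minimality,
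$$|S|\le\nu(L-1)+1<L/n+1<2L/n.$$
Minimality also gives $\nu(\lfloor L/2\rfloor)<L/(2n)$. So at least $L/(2n)$ elements $s\in S$ satisfy $s\ge\lfloor L/2\rfloor$. Each of them has $s+1\ge L/2$ representations as $x+y$ with $0\le x,y<L$. Therefore
$$\mathbb P(x_i+y_j\in S)\ge\frac{L}{2n}\cdot\frac L2\cdot\frac1{L^2}=\frac1{4n}.$$

Call a position $(i,j)$ *marked* if $x_i+y_j\in S$. Call it a *pivot* if it is marked and no other position in its row or column is marked.

Given $x_i$ and $y_j$, each of the other $2(m-1)<n/4$ positions in that row or column is marked with probability at most $|S|/L<2/n$. So $(i,j)$ is a pivot with probability at least $1/(8n)$. The expected number of pivots is at least $m^2/(8n)\ge n/512$.

Distinct pivots lie in distinct rows and columns. Let $(i,j)$ and $(i',j')$ be distinct pivots with $x_i\le x_{i'}$. Then
$$x_i+y_{j'}\le x_{i'}+y_{j'}<L.$$
The position $(i,j')$ is not marked, so $e(x_i+y_{j'})=0$. If we order the pivots by nondecreasing $x_i$, their rows and columns therefore form a triangular submatrix with nonzero diagonal. Thus the rank is at least the number of pivots. ∎

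## 3. Rigidity of periodic integer sequences

From now on, $\varepsilon=10^{-4}$.

**Proposition 6.** Let $n\ge2$ be an integer, and let $N$ be a positive integer all of whose prime factors are at least $n$. Let $f:\mathbb N_0\to\mathbb Z$ have period $N$. Suppose that
$$f(j)=\sum_{\lambda}a_\lambda\zeta_\lambda^{\,j}+r(j),$$
where the sum is finite, $|\zeta_\lambda|=1$, and
$$\sum_\lambda\log(1+n|a_\lambda|)\le\varepsilon n,\qquad \sup_{L\ge1}\frac1L\sum_{j=0}^{L-1}|r(j)|^2\le\frac\varepsilon n.\tag{4}$$
Then $f$ is constant on the integers $j$ with $n/2\le j<n$.

*Proof.* Take $m\le n$ and any $x_1,\dots,x_m,y_1,\dots,y_m\in\mathbb N_0$. The matrix $(a_\lambda\zeta_\lambda^{x_i+y_j})_{i,j}$ has the form $vw^{\mathsf T}$ with $|v||w|=m|a_\lambda|$. Lemma 4 gives
$$(\log2)\operatorname{rank}\bigl(f(x_i+y_j)\bigr)\le2\varepsilon n+\sum_{i,j}|r(x_i+y_j)|^2.\tag{5}$$

*Step 1: an initial recurrence.* By (4),
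$$\sum_{0\le i,j<n}|r(i+j)|^2\le n\sum_{s<2n}|r(s)|^2\le2\varepsilon n.$$
By (5), the Hankel matrix $(f(i+j))_{0\le i,j<n}$ has rank at most $4\varepsilon n/\log2\le6\varepsilon n$. Hence, for some $0\le k\le6\varepsilon n$, row $k$ is a rational combination of rows $0,\dots,k-1$:
$$f(j+k)=\sum_{i<k}b_if(j+i)\qquad(0\le j<n).$$

Let $u:\mathbb N_0\to\mathbb Q$ satisfy this recurrence for all $j\ge0$, with $u(j)=f(j)$ for $j<k$. If $k=0$, this means $u=0$. Then $e=f-u$ vanishes on $\{0,\dots,n-1\}$. The shifts of $u$ span a space of dimension at most $k$, so every matrix $(u(x_i+y_j))$ has rank at most $k$.

*Step 2: the recurrence remains accurate at every length.* With $\nu$ as in Lemma 5, we claim that
$$\nu(L)<L/n\qquad\text{for all }L\ge1.\tag{6}$$

Otherwise, take $L$, $m$ and the random points from Lemma 5. The sum $x_i+y_j$ is less than $2L$, and takes each value with probability at most $1/L$. By (4), $\mathbb E|r(x_i+y_j)|^2\le2\varepsilon/n$. So (5) gives $\mathbb E\operatorname{rank}(f(x_i+y_j))\le6\varepsilon n$. It follows that
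$$\frac n{512}\le\mathbb E\operatorname{rank}\bigl(e(x_i+y_j)\bigr)\le6\varepsilon n+k\le12\varepsilon n.$$
This is false for $\varepsilon=10^{-4}$, which proves (6).

*Step 3: $u$ is eventually periodic.* If $k=0$, the proposition already follows from Step 1. So assume $k\ge1$, and put
$$w(j)=u(j+N)-u(j)=e(j)-e(j+N).$$
By (6), the support of $w$ has upper density at most $2/n<1/k$. Hence $w$ has $k$ consecutive zeros. It satisfies the same recurrence as $u$, so $w(j)=0$ for all $j\ge J$, for some $J$.

*Step 4: rationality.* Let $z$ act on sequences as the shift. Both $Q(z)=z^k-\sum_{i<k}b_iz^i$ and $z^J(z^N-1)$ annihilate $u$. So does their greatest common divisor in $\mathbb Q[z]$, which has degree at most $k$.

Every irreducible factor of $z^N-1$ other than $z-1$ is a cyclotomic polynomial of some order $\ell\mid N$ with $\ell>1$. Its degree is $\phi(\ell)\ge n-1>k$. The greatest common divisor therefore divides $z^k(z-1)$. Thus $u(j)$ is constant for $j\ge k$. Since $k\le n/2$ and $f(j)=u(j)$ for $j<n$, the proposition follows. ∎

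## 4. The cost of one step

For a function $F$ on a finite abelian group, define
$$\Phi_F(t)=\sum_{\gamma\ne1}\log\bigl(1+t^2|\widehat F(\gamma)|^2\bigr).$$
Integration by parts gives $\int_0^\infty\log(1+a^2t^2)\,t^{-2}dt=\pi a$ for $a\ge0$. Hence
$$\pi\sum_{\gamma\ne1}|\widehat F(\gamma)|=\int_0^\infty\Phi_F(t)\,\frac{dt}{t^2}.\tag{7}$$

**Proposition 7.** Let $G$ be a nontrivial finite abelian group, and let $p$ be the least prime factor of $|G|$. Let $F:G\to\mathbb Z$ have variance $V$. Then
$$\Phi_F(t)\ge10^{-7}\min(t,\,t^2V)\qquad(1\le t\le p).$$

*Proof.* By Parseval, $V=\sum_{\gamma\ne1}|\widehat F(\gamma)|^2$. Thus
$$\Phi_F(t)\ge\log(1+t^2V)\ge(\log2)\min(1,t^2V).$$
This suffices when $t\le10^6$.

Suppose $t>10^6$, and let $n$ be the largest even integer not exceeding $t$. Then $10^6\le n\le p$, $n\ge t/2$ and $\Phi_F(t)\ge\Phi_F(n)$. We are done unless
$$\Phi_F(n)\le\varepsilon n/10,\tag{8}$$
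so assume this. Subtracting an integer from $F$ changes neither $\Phi_F$ nor $V$, so we may also assume $|\mathbb EF|\le1$.

Let $\Lambda$ consist of the trivial character and all $\gamma$ with $|\widehat F(\gamma)|>1/n$. Put $\rho=F-\sum_{\gamma\in\Lambda}\widehat F(\gamma)\gamma$. From (8) and $n\ge10^6$ we get
$$\sum_{\gamma\in\Lambda}\log(1+n|\widehat F(\gamma)|)\le\log(1+n)+\Phi_F(n)\le\varepsilon n,\qquad|\Lambda|\le1+\frac{\Phi_F(n)}{\log2}\le\varepsilon n.\tag{9}$$
Since $\log(1+a)\ge a\log2$ for $0\le a\le1$, we also have
$$n^2\,\mathbb E|\rho|^2\le\frac{\Phi_F(n)}{\log2}\le\frac{\varepsilon n}4.\tag{10}$$

*$F$ is constant on most short progressions.* Choose $x,y\in G$ independently and uniformly. The integer sequence
$$f(j)=F(y+jx)=\sum_{\gamma\in\Lambda}\widehat F(\gamma)\gamma(y)\,\gamma(x)^j+\rho(y+jx)$$
has period $|G|$. By (9), it satisfies the first condition in (4). By (2) and (10), it satisfies the second with probability at least $3/4$. By Proposition 6, with probability at least $3/4$ the function $F$ is constant on the $h=n/2$ points
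$$y+jx,\qquad n/2\le j<n.$$
These points are uniform and pairwise independent, because differences of distinct indices are coprime to $|G|$.

*$F$ is constant outside a small set.* Let $b\in\mathbb Z$ be a median of $F$. Let $B$ be either $\{F<b\}$ or $\{F>b\}$, and let $\beta\le1/2$ be its density. Let $Z$ count the indices $j$ above for which $y+jx\in B$. Then $Z$ has mean $h\beta$ and variance at most $h\beta$.

With probability at least $3/4$ we have $Z\in\{0,h\}$, and then $|Z-h\beta|\ge h\beta$. Therefore $\frac34h^2\beta^2\le h\beta$, which gives $\beta\le3/n$. So $E=F-b$ is supported on a set of density at most $6/n$.

*Conclusion.* By Cauchy–Schwarz, $|\widehat E(\gamma)|^2\le(6/n)\,\mathbb E|E|^2$ for every $\gamma$. By (9),
$$\sum_{\gamma\in\Lambda}|\widehat E(\gamma)|^2\le6\varepsilon\,\mathbb E|E|^2.$$
Outside $\Lambda$ we have $\widehat E=\widehat F$. Hence $\mathbb E|\rho|^2\ge\frac12\mathbb E|E|^2\ge V/2$. The first inequality in (10) now gives
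$$\Phi_F(t)\ge\frac{\log2}2\,n^2V\ge\frac{\log2}8\,t^2V.\qquad∎$$

**Corollary 8.** Let $G$ and $p$ be as in Proposition 7. If $F:G\to\mathbb Z$ has mean $\alpha$, then
$$\int_1^p\Phi_F(t)\,\frac{dt}{t^2}\ge\pi c\log(1+p\|\alpha\|).$$

*Proof.* Put $\theta=\|\alpha\|$ and $a=\lfloor\alpha\rfloor$. Since $F$ is integer-valued, $(F-a)(F-a-1)\ge0$. Taking means gives $V\ge\theta(1-\theta)\ge\theta/2$. Therefore
$$\int_1^p\min(1/t,V)\,dt\ge\frac12\int_1^p\frac{\theta\,dt}{1+t\theta}=\frac12\log\Bigl(1+\frac{(p-1)\theta}{1+\theta}\Bigr).$$
As $p-1\ge p/2$ and $1+\theta\le3/2$, the right side is at least $\frac12\log(1+p\theta/3)\ge\frac16\log(1+p\theta)$. Apply Proposition 7, noting that $10^{-7}/6>\pi c$. ∎

Together with (7), this already proves Corollary 2.

## 5. The residual chain: proof of Theorem 1(a)

Let $G=\mathbb F_p^d$ and $0\le s<d$. For a subspace $H$ of dimension $s$, define the *residual*
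$$F_H(x)=\sum_{h\in H}F(x+h).$$
It is integer-valued, its mean is $p^s\alpha$, and
$$\widehat{F_H}=p^s\,\widehat F\cdot1_{H^\perp}.$$

Choose $H$ uniformly among the subspaces of dimension $s$. A given nontrivial character lies in $H^\perp$ with probability $(p^{d-s}-1)/(p^d-1)\le p^{-s}$. Hence
$$\mathbb E_H\Phi_{F_H}(t)\le p^{-s}\,\Phi_F(p^st).$$
Apply Corollary 8 to each $F_H$ and average:
$$\int_{p^s}^{p^{s+1}}\Phi_F(\tau)\frac{d\tau}{\tau^2}=\int_1^pp^{-s}\Phi_F(p^st)\frac{dt}{t^2}\ge\pi c\log\bigl(1+p\|p^s\alpha\|\bigr).$$
The intervals $[p^s,p^{s+1})$ are disjoint. Summing over $s$ and using (7) proves the claim. ∎

## 6. Sharpness: proof of Theorem 1(b)

An interval of $\ell\ge1$ residues in $\mathbb Z/p\mathbb Z$ has $k$-th Fourier coefficient of modulus at most $\min(\ell/p,\,1/(2|k|))$ for $|k|\le p/2$. Splitting the sum at $|k|=p/\ell$ shows that its Wiener norm is $O(\log(1+\ell))$.

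Represent the coordinates of $x\in\mathbb F_p^d$ by $0,\dots,p-1$, and put $\xi(x)=\sum_{i=1}^dx_ip^{-i}$. For $0\le s\le d$, let $\alpha_s\in[0,1]$ be a multiple of $p^{-s}$ nearest to $\alpha$, and let $A_s=\{x:\xi(x)<\alpha_s\}$. Then $A_0$ is empty or the whole group, and $A=A_d$ has density $\alpha$.

Since $|\alpha_{s+1}-\alpha|\le|\alpha_s-\alpha|$, the integer $\ell_s=p^{s+1}|\alpha_{s+1}-\alpha_s|$ satisfies
$$\ell_s\le2p\|p^s\alpha\|\le p.$$
So $1_{A_{s+1}}-1_{A_s}$ is, up to sign, the indicator of a product set. In this set $x_1,\dots,x_s$ are fixed, $x_{s+1}$ ranges over an interval of $\ell_s$ residues, and the other coordinates are free.

The Wiener norm is multiplicative on such products. A point and the whole of $\mathbb F_p$ both have norm $1$. Telescoping gives
$$\|\widehat{1_A}\|_1\le1+O\Bigl(\sum_{s<d}\log(1+\ell_s)\Bigr)\le1+O(\mathcal G_p(\alpha)).$$
Finally, the largest $s$ with $p^s\alpha\notin\mathbb Z$ has $\|p^s\alpha\|\ge1/p$. Thus $\mathcal G_p(\alpha)\ge\log2$, and the term $1$ is absorbed. ∎

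## 7. Other groups

*Proof of Theorem 3.* We may assume $\|\widehat{1_A}\|_1<\infty$. Then $1_A$ agrees almost everywhere with a continuous function $F$, which must be $\{0,1\}$-valued. By uniform continuity, $F$ is invariant under translation by a neighbourhood of $0$, and hence by an open subgroup $K$. So $F$ descends to the finite group $G/K$, with the same mean and Wiener norm. If $G/K$ is trivial, then $\alpha\in\{0,1\}$ and there is nothing to prove.

In case (a), the dual of $G/K$ is a subgroup of $\widehat G$. By Cauchy's theorem, the least prime factor of $|G/K|$ exceeds $M$. Apply Corollary 8 and (7).

In case (b), $G/K\cong\mathbb F_p^d$ for some $d$, and Theorem 1(a) applies. If $p=2$ and $|\alpha-1/3|\le\eta\le 1/6$, then $\|2^s\alpha\|\ge1/6$ whenever $2^s\eta\le1/6$. Hence $\mathcal G_2(\alpha)\gg\log(1/\eta)$. ∎

Sanders [12, §2] also conjectured the following for every compact abelian group $G$. If $A$ has density $\alpha$, and $\|\alpha|\Gamma|\|\gg1$ for all subgroups $\Gamma\le\widehat G$ of order at most $M$, then $\|\widehat{1_A}\|_1\gg\log M$. Theorem 3 proves this in the two cases that motivated it. It fails in general.

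**Proposition 9.** There are arbitrarily large odd $N$ and sets $A\subset\mathbb Z/N\mathbb Z$ with $|A|=(N-1)/2$ and $\|\widehat{1_A}\|_1\ll\log\log N$.

*Proof.* Take the odd terms of Sylvester's sequence: $s_1=3$ and $s_{j+1}=s_j^2-s_j+1$. Put $P=s_1\cdots s_k$. Induction gives
$$s_{k+1}-1=2P\ge2^{2^k},\qquad\sum_{j=1}^k\frac1{s_j}=\frac12-\frac1{2P}.$$
Let $q=2k+1$ and $N=qP$. Let $A$ be the union of the classes $j\bmod q$ and $k+j\bmod qs_j$, for $1\le j\le k$. These $2k$ cosets are disjoint, because they lie in different classes modulo $q$. Their total density is
$$\frac1q\Bigl(k+\frac12-\frac1{2P}\Bigr)=\frac12-\frac1{2N}.$$
Each coset has Wiener norm $1$, so $\|\widehat{1_A}\|_1\le2k\ll\log\log N$. ∎

In this example every subgroup $\Gamma$ of the dual has odd order. Hence $\|\alpha|\Gamma|\|=\frac12-\frac{|\Gamma|}{2N}\ge\frac13$ whenever $|\Gamma|\le M:=N/3$, while the norm is only $O(\log\log M)$.

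## References

1. M. Grezet, R. Freij-Hollanti, T. Westerbäck and C. Hollanti, *Alphabet-dependent bounds for linear locally repairable codes based on residual codes*, arXiv:1810.08510.
2. S. V. Konyagin, *On a problem of Littlewood*, Math. USSR-Izv. 18 (1982), 205–225.
3. O. C. McGehee, L. Pigno and B. Smith, *Hardy's inequality and the $L^1$ norm of exponential sums*, Ann. of Math. 113 (1981), 613–618.
4. *A proof of the inverse and strong Littlewood conjectures*, preprint (2026), arXiv:2612.03970.
5. B. J. Green and S. V. Konyagin, *On the Littlewood problem modulo a prime*, Canad. J. Math. 61 (2009), 141–164.
6. T. Sanders, *The Littlewood–Gowers problem*, J. Anal. Math. 101 (2007), 123–162.
7. S. V. Konyagin and I. D. Shkredov, *A quantitative version of the Beurling–Helson theorem*, Funct. Anal. Appl. 49 (2015), 110–121.
8. S. V. Konyagin and I. D. Shkredov, *On the Wiener norm of subsets of $\mathbb Z_p$ of medium size*, J. Math. Sci. 218 (2016), 599–608.
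9. T. Schoen, *On the Littlewood conjecture modulo prime*, Mosc. J. Comb. Number Theory.
10. T. Sanders, *Bounds in Cohen's idempotent theorem*, arXiv:1610.07092.
11. M. R. Gabdullin, *Lower bounds for the Wiener norm in $\mathbb Z_p^d$*, arXiv:1908.10723.
12. T. Sanders, *The $\ell^1$-norm of the Fourier transform on compact vector spaces*, arXiv:math/0605519.
13. R. Salem, *Algebraic Numbers and Fourier Analysis*, Heath, 1963.
14. P. Gopalan, R. O'Donnell, R. Servedio, A. Shpilka and K. Wimmer, *Testing Fourier dimensionality and sparsity*, SIAM J. Comput. 40 (2011), 1075–1100.
15. M. Einsiedler and T. Ward, *Ergodic Theory with a View towards Number Theory*, Springer, 2011.
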